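\documentclass[11pt,reqno]{amsart}

\usepackage[hmargin=3.5cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[Singular foliations of $b$-contact structures]{Prescribing the singular foliation of $b$-contact structures in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an existence $h$-principle for $b$-contact structures with prescribed singular foliation in every dimension $2n+1\geq 7$. If the two halves of the critical hypersurface are $2$-connected relative to the proposed dividing set, the only obstruction is an identity between Euler numbers. The main step is an existence $h$-principle for $2n$-dimensional Liouville domains with handles of index up to $2n-3$. Without the connectivity hypothesis, we show that the statement fails in dimension five, and in higher dimensions we reduce it to the existence of Liouville forms on each half separately.
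\end{abstract}

\maketitle

\section{Introduction}

A $b$-contact structure on a manifold $M^{2n+1}$ is a contact structure on the complement of a hypersurface $Z$, with a logarithmic singularity along $Z$. These structures were introduced by Miranda and Oms \cite{MO}, and they form a class of Jacobi structures of non-constant rank. The associated singular foliation is described by a hypersurface $\Gamma\subset Z$, the \emph{dividing set}, which cuts $Z$ into two halves $Z_+$ and $Z_-$. The leaves are the connected components of $M\setminus Z$, of $Z\setminus \Gamma$ and of $\Gamma$.

In this article, we ask which singular foliations occur. Cardona and Oms answered this question in dimension three \cite[Theorem 1]{CO}: the dividing set can be prescribed in any homotopy class of $b$-plane fields, subject to a relation between $\chi(Z_+)-\chi(Z_-)$ and the Euler class. In higher dimensions they proved that every formal $b$-contact structure is homotopic to a genuine one \cite[Theorem 2]{CO}. There the dividing set is produced by the convex hypersurface theory of \cite{HH,EP}, and it cannot be prescribed. The same holds for the fold in the related existence theorem of Breen \cite{Br}.

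Our main result extends the three-dimensional existence theorem to all dimensions greater than five. A \emph{separating hypersurface} $\Gamma\subset Z$ is the regular zero set of a function $f$, and it always comes with the decomposition $Z_\pm=\{\pm f\geq 0\}$. A $b$-contact structure is \emph{fully overtwisted} if it is overtwisted on each component of $M\setminus Z$. We write $e(\xi)\in H^{2n}(M;\ZZ)$ for the Euler class of a formal $b$-contact structure $\xi$.

\begin{thm}[Theorem \ref{thm:main}]\label{thmA}
Let $\xi$ be a formal $b$-contact structure on a closed oriented $b$-manifold $(M,Z)$ of dimension $2n+1\geq 7$. Let $\Gamma\subset Z$ be a separating hypersurface such that the pairs $(Z_+,\Gamma)$ and $(Z_-,\Gamma)$ are $2$-connected. Then $\xi$ is homotopic to a fully overtwisted $b$-contact structure with dividing set $\Gamma$ if and only if
\begin{equation}\label{eq:euler}
\chi(Z'\cap Z_+)-\chi(Z'\cap Z_-)=\langle e(\xi),[Z']\rangle
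\end{equation}
for every connected component $Z'$ of $Z$.
\end{thm}

For instance, if $n\geq 3$, a closed simply connected hypersurface of $S^{2n}$ is the dividing set of a $b$-contact structure on $(S^{2n+1},S^{2n})$ exactly when its two sides have the same Euler characteristic (Corollary \ref{cor:sphere}).

The difficulty in higher dimensions is that $Z_+$ and $Z_-$ have to be Liouville domains with the same contact boundary. Eliashberg's theorem \cite{El90} provides a Liouville form, in fact a Weinstein structure, when all handles have index at most $n$. It therefore applies only if $(Z_\pm,\Gamma)$ is $(n-1)$-connected. Liouville domains that need handles of higher index have been obtained from special algebraic and dynamical constructions \cite{McD91,Ge94,Mi,MNW,Hu}. Eliashberg and Murphy \cite{EM} proved an $h$-principle for Liouville cobordisms with no restriction on the indices, but it requires an overtwisted concave boundary, so it does not produce domains. We remove that requirement in all but the top two indices.

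\begin{thm}[Theorem \ref{thm:liouville}]\label{thmB}
Let $W$ be a compact manifold of dimension $2n\geq 6$ built from handles of index at most $2n-3$. Then every non-degenerate two-form on $W$ is homotopic to $d\lambda$, where $(W,\lambda)$ is a Liouville domain. The same holds for cobordisms, with an arbitrary contact structure prescribed on the concave boundary.
\end{thm}

To our knowledge, no existence $h$-principle for Liouville domains was known beyond index $n$. Theorem \ref{thmB} goes past this bound for every $n\geq 4$. It shows, for example, that $X\times D^3$ is a Liouville domain for every closed stably almost complex manifold $X$ of odd dimension at least three.

The idea of the proof is to apply the theorem of Eliashberg and Murphy in codimension two. We enclose the attaching sphere of a handle in a closed submanifold $N$ of codimension two in the contact boundary. By a theorem of Casals, Pancholi and Presas \cite{CPP}, we can make $N$ an overtwisted contact submanifold, even though the ambient manifold may be tight. We then attach the handle to $N$ using \cite{EM}, and multiply the resulting cobordism by a small disc. Products with a \emph{large} disc, which preserve overtwistedness \cite{CMP}, are an ingredient of \cite{EM}, and other handles of product type were studied by Avdek \cite{Av}. To deduce Theorem \ref{thmA}, the contact structures induced on $\Gamma$ by the two halves must be made equal. For this we use Lazarev's stacking of Weinstein cobordisms \cite{La}, which we refine to keep track of the gluing map and of the homotopy class.

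The ideal statement would be that \eqref{eq:euler} suffices for every $\Gamma$ that meets each component of $Z$, as in dimension three. In this generality it is false.

\begin{thm}[Theorem \ref{thm:five}]\label{thmC}
There is a $b$-manifold $(S^5,Z)$, with $Z$ connected, and a separating three-sphere $\Gamma\subset Z$ that satisfies \eqref{eq:euler} for every formal $b$-contact structure, but is not the dividing set of any $b$-contact structure.
\end{thm}

In dimension five the bound $2n-3$ on the indices is thus optimal. In dimension at least seven, we do not decide whether the connectivity hypothesis can be dropped. We do prove, for an arbitrary $\Gamma$, that the problem reduces to finding a Liouville form on each half separately (Theorem \ref{thm:criterion}). What remains open is the extension of Theorem \ref{thmB} to handles of index $2n-2$ and $2n-1$.

\subsection*{Organization of the article}
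Section \ref{sec:prel} fixes the conventions and states the results that we quote. Theorem \ref{thmB} is proved in Section \ref{sec:liouville}. In Section \ref{sec:convex} we study invariant contact forms with a given dividing set, and in Section \ref{sec:fot} we prove Theorem \ref{thmA}. Section \ref{sec:towards} treats dimension five and the remaining cases.

\section{Preliminaries}\label{sec:prel}

\subsection{Contact topology}

All contact structures are cooriented. An \emph{almost contact structure} on an oriented vector bundle $E$ of rank $2m+1$ is a pair $(a,b)$ of a one-form and a two-form on $E$ with $a\wedge b^m>0$. Up to contractible choices, it is a unit section $\rho$ of $E$ together with a non-degenerate two-form on $\rho^\perp$ inducing the orientation. Every homotopy of $\rho$ lifts to a homotopy of almost contact structures. A contact form $\alpha$ defines the almost contact structure $(\alpha,d\alpha)$.

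We use overtwistedness only through the quoted theorems. For the following formulation, see also \cite[Section 1]{EM}.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{BEM}}]\label{thm:BEM}
Let $Y$ be a connected manifold of odd dimension at least three.
\begin{enumerate}
\item An almost contact structure on $Y$ that is genuine near a closed subset $A\neq Y$ is homotopic, relative to $A$, to an overtwisted contact structure.
\item If $Y$ is closed, a path of almost contact structures between two overtwisted contact structures is homotopic, with fixed ends, to a path of contact structures.
\end{enumerate}
\end{theorem}

Let $(N,\xi_N)$ and $(Y,\xi)$ be contact manifolds. A bundle monomorphism $F\colon TN\to TY$ is \emph{isocontact} if $F^{-1}(\xi)=\xi_N$ and $F$ respects the coorientations and the conformal symplectic structures. An embedding is isocontact if its differential is.

\begin{theorem}[{\cite[Theorem 2]{CPP}}, see also \cite{HH}]\label{thm:CPP}
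Suppose that $N$ is closed and that $\dim Y=\dim N+2\geq 5$. Let $f\colon N\to Y$ be an embedding such that $df$ is homotopic, through monomorphisms covering $f$, to an isocontact monomorphism. Then $f$ is isotopic to an isocontact embedding.
\end{theorem}

\subsection{Liouville cobordisms}\label{ss:cob}

Cobordisms are compact, and $\partial_-W$ may be empty. We coorient $\partial_-W$ inwards and $\partial_+W$ outwards. A \emph{Liouville form} on $W^{2n}$ is a one-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $X$ defined by $\iota_Xd\lambda=\lambda$ is positively transverse to $\partial_\pm W$. It induces contact structures on $\partial_\pm W$. If $\partial_-W=\emptyset$, then $(W,\lambda)$ is a \emph{Liouville domain}. It is \emph{Weinstein} if $X$ is gradient-like for a Morse function that has $\partial_\pm W$ as regular level sets. In that case the stable manifolds of $X$ have dimension at most $n$; see \cite{CE}.

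After multiplying $\lambda$ by a positive constant and adding a piece of symplectization, we can prescribe the contact form on either $\partial_-W$ or $\partial_+W$. In particular, two Liouville cobordisms can be concatenated as soon as the contact structures agree. We make these adjustments without further mention.

An \emph{almost symplectic form} is a non-degenerate two-form. Along a cooriented hypersurface $Y$ with transverse coordinate $s$, it can be written as $\eta=ds\wedge a+b$, where $(a,b)$ is an almost contact structure on $Y$. We say that $\eta$, or $(a,b)$, is \emph{adapted} to a contact structure $\xi=\ker\alpha$ on $Y$ if $b|_\xi$ is a positive multiple of $d\alpha|_\xi$ and $a\wedge b^{n-1}$ gives the contact orientation. The adapted pairs form a contractible space, since $b$ ranges over a convex set and so does $a$ when $b$ is fixed. Hence homotopies through adapted forms can be glued along $Y$.

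An almost symplectic form $ds\wedge a_s+b_s$ on $[0,1]\times Y$ is the same thing as a path $(a_s,b_s)$ of almost contact structures on $Y$. For a Liouville form $\lambda$ on $[0,1]\times Y$, we denote by $p(\lambda)$ the path given by $d\lambda$. We identify adapted pairs with the contact structure itself when speaking of the ends of a path.

\begin{theorem}[\cite{El90}, {\cite[Theorem 13.1]{CE}}]\label{thm:El}
Let $W$ be a cobordism of dimension $2n\geq 6$ built on $\partial_-W$ from handles of index at most $n$. An almost symplectic form adapted to a contact structure $\xi$ on $\partial_-W$ is homotopic, through such forms, to $d\lambda$ for a Liouville form $\lambda$ inducing $\xi$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{EM}}]\label{thm:EM}
Let $C$ be a connected cobordism of even dimension at least six between non-empty contact manifolds $(\partial_\pm C,\xi_\pm)$, with $\xi_-$ overtwisted. An almost symplectic form adapted to $\xi_\pm$ is homotopic, through such forms, to $d\lambda$ for a Liouville form $\lambda$ inducing $\xi_\pm$.
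\end{theorem}

\begin{theorem}[{\cite[Theorem 8.6]{CMP}}]\label{thm:CMP}
For every closed connected contact manifold $(Y,\xi)$ of dimension at least five, there is a Weinstein structure on $[0,1]\times Y$ that induces $\xi$ on $\{1\}\times Y$ and an overtwisted contact structure on $\{0\}\times Y$.
\end{theorem}

\subsection{$b$-contact structures}\label{ss:b}

We refer to \cite{MO,CO} for details. A $b$-manifold $(M,Z)$ is a manifold $M^{2n+1}$ with a closed hypersurface $Z$. The vector fields tangent to $Z$ are the sections of a vector bundle ${}^bTM$, and forms on this bundle are called $b$-forms. As in \cite{CO}, an \emph{oriented} $b$-manifold has $M$ orientable, $Z$ separating and ${}^bTM$ oriented. A \emph{formal $b$-contact structure} is an almost contact structure on ${}^bTM$. One exists if and only if $M$ is stably almost complex \cite[Section 4.1]{CO}. A (positive) \emph{$b$-contact structure} is the kernel of a $b$-form $\alpha$ with $\alpha\wedge(d\alpha)^n>0$.

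Fix a collar of $Z$ with transverse coordinate $z$. Then ${}^bTM|_Z$ is the bundle
$$E=\R\nu\oplus TZ,\qquad \nu=z\,\partial_z,$$
and we orient $Z$ so that this splitting is positive. We also identify $E$ with $T(\R\times Z)|_{\{0\}\times Z}$ by setting $\nu=\partial_t$. Along $Z$, a $b$-form of degree one and its differential read
$$\alpha=u\frac{dz}{z}+\beta,\qquad d\alpha=du\wedge\frac{dz}{z}+d\beta,$$
with $u\in C^\infty(Z)$ and $\beta\in\Omega^1(Z)$. So $\alpha$ is $b$-contact near $Z$ if and only if the $\R$-invariant form $u\,dt+\beta$ is a positive contact form on $\R\times Z$, that is,
\begin{equation}\label{eq:contact}
u\,(d\beta)^n+n\,\beta\wedge du\wedge(d\beta)^{n-1}>0 .
\end{equation}
The two forms then define the same almost contact structure on $E$. By \eqref{eq:contact}, zero is a regular value of $u$. The \emph{dividing set} of either form is the separating hypersurface $\Gamma=\{u=0\}$, with $Z_\pm=\{\pm u\geq0\}$. It determines the singular foliation as described in the introduction \cite[Section 3]{CO}.

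\section{Liouville structures beyond the middle dimension}\label{sec:liouville}

We write $D^2_\varepsilon\subset\R^2$ for the disc of radius $\varepsilon$, and $\mu=\frac12(x\,dy-y\,dx)$.

\subsection{Attaching a cobordism in codimension two}

We first note that there is no formal obstruction to making a framed submanifold of codimension two into an overtwisted contact submanifold.

\begin{lemma}\label{lem:divisor}
Let $(Y,\xi)$ be a contact manifold of dimension $2n-1\geq5$, let $N$ be a closed connected oriented manifold of dimension $2n-3$, and let $\varphi\colon N\times D^2\to Y$ be an orientation preserving embedding. There are an overtwisted positive contact form $\alpha_N$ on $N$, a number $\varepsilon>0$, and an isocontact embedding
$$\psi\colon\big(N\times D^2_\varepsilon,\ker(\alpha_N+\mu)\big)\longrightarrow (Y,\xi)$$
that is smoothly isotopic to the restriction of $\varphi$.
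\end{lemma}

\begin{proof}
Choose a compatible complex structure $J$ on $\xi$ and a metric on $Y$ for which $J$ is orthogonal. Let $R$ be the positive unit normal of $\xi$. Put $f=\varphi|_{N\times\{0\}}$, and let $(e_1,e_2)$ be the orthonormal frame of the normal bundle of $f$ determined by $\varphi$.

The unit sphere bundle of $f^*TY$ has fibre $S^{2n-2}$, and $\dim N<2n-2$. Hence $e_2$ is homotopic to $R$. Cover this homotopy by orthogonal automorphisms of $f^*TY$, starting at the identity. They carry $e_1$ to a unit section $e$ of $\xi$. Next, rotate $R$ to $Je$ in the plane that these two vectors span. We obtain an orthogonal automorphism $A$ of $f^*TY$, homotopic to the identity, with $Ae_1=e$ and $Ae_2=Je$.

The monomorphism $F=A\circ df$ maps $TN$ onto $\R R\oplus\xi'$, where $\xi'$ is the complex orthogonal complement of $e$ in $\xi$. It therefore induces an almost contact structure on $N$, which is positive because $\varphi$ preserves orientations. By Theorem \ref{thm:BEM}, this structure is homotopic to an overtwisted contact structure $\ker\alpha_N$. Covering the homotopy by automorphisms of $TN$, we deform $F$ to a monomorphism that is isocontact for $\ker\alpha_N$.

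By Theorem \ref{thm:CPP} and isotopy extension, we may now assume that $f$ is an isocontact embedding of $(N,\ker\alpha_N)$. Its conformal symplectic normal bundle has rank two, so the positive trivialization given by $\varphi$ is conformally symplectic. The contact neighborhood theorem \cite[Theorem 2.5.15]{Ge} gives an isocontact embedding $\psi$ that extends $f$ and induces this trivialization up to homotopy. It is isotopic to $\varphi$ by uniqueness of tubular neighborhoods.
\end{proof}

We have no control on $\varepsilon$. The point of the next lemma is that none is needed.

\begin{lemma}\label{lem:attach}
Let $(Y,\xi)$ be a closed contact manifold of dimension $2n-1$, and let $(C,\lambda_C)$ be a Liouville cobordism of dimension $2n-2$. Write $N=\partial_-C$ and $\alpha_N=\lambda_C|_N$. Let $\psi\colon (N\times D^2_\varepsilon,\ker(\alpha_N+\mu))\to (Y,\xi)$ be an isocontact embedding, and choose a contact form $\alpha$ for $\xi$ with $\psi^*\alpha=\alpha_N+\mu$. For $0<\delta<\varepsilon$, the forms $e^s\alpha$ and $\lambda_C+\mu$ define a Liouville form on
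$$W=\big([-1,0]\times Y\big)\cup_\psi\big(C\times D^2_\delta\big),\qquad \partial_-W=\{-1\}\times Y,$$
after rounding the corners.
\end{lemma}

\begin{proof}
The Liouville flow of $C$ gives a collar $[0,s_0)\times N$ on which $\lambda_C=e^s\alpha_N$. The embedding
$$[0,s_0)\times N\times D^2_\delta\longrightarrow \R\times Y,\qquad (s,q,w)\longmapsto\big(s,\psi(q,e^{-s/2}w)\big),$$
pulls $e^s\alpha$ back to $e^s\alpha_N+\mu$. Using it as a chart, the two forms glue to a smooth one-form with symplectic differential.

The Liouville field is $\partial_s$ on $[-1,0]\times Y$. On $C\times D^2_\delta$ it is the sum of the Liouville field of $C$ and the radial field $\frac12(x\partial_x+y\partial_y)$. So it points out of each of the three faces of the positive boundary, namely
$$\{0\}\times \big(Y\setminus\psi(N\times \operatorname{int}D^2_\delta)\big),\qquad C\times\partial D^2_\delta,\qquad \partial_+C\times D^2_\delta .$$
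The last two faces meet in a convex corner, which can be rounded transversely to the Liouville field. Near the corner between the first two, the boundary is the graph in $\R\times Y$ of the function $\psi(q,w)\mapsto\max\{0,2\log(\delta/|w|)\}$. We smooth this function near $|w|=\delta$. Its graph remains transverse to $\partial_s$.
\end{proof}

\subsection{The $h$-principle}

\begin{theorem}\label{thm:liouville}
Let $W$ be a cobordism of dimension $2n\geq6$ built on $\partial_-W$, which may be empty, from handles of index at most $2n-3$. Let $\xi$ be any contact structure on $\partial_-W$, and let $\eta$ be an almost symplectic form on $W$ adapted to $\xi$. Then $\eta$ is homotopic, through forms adapted to $\xi$, to $d\lambda$ for a Liouville form $\lambda$ inducing $\xi$.
\end{theorem}

\begin{proof}
It is enough to treat a single handle. Indeed, suppose that $W$ is the concatenation of $W_1$ and $W_2$, and that the theorem holds for both. Apply it to $W_1$ and extend the homotopy to $W$. The resulting form on $W_2$ is adapted to the contact structure obtained on $\partial_+W_1$. We apply the theorem to $W_2$, and glue the Liouville forms and the homotopies as in Section \ref{ss:cob}.

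So let $W$ be obtained from $[-1,0]\times Y$ by attaching one handle of index $k$. If $k\leq n$, we use Theorem \ref{thm:El}. Assume that $n<k\leq 2n-3$. Then $n\geq4$, and $m=2n-2-k$ is at least one.

\smallskip
\noindent\emph{Step 1: the handle as a product.}
The attaching map is an embedding of $S^{k-1}\times D^{m+2}$ in $Y$. Take the standard $S^m\times D^2\subset D^{m+2}$, and put $N=S^{k-1}\times S^m$. This is a closed connected manifold of dimension $2n-3$, and the attaching map restricts to an embedding $\varphi\colon N\times D^2\to Y$. We orient $N$ so that $\varphi$ preserves orientations. Choose a disc $D^m\subset S^m$ and let
$$C=\big([0,1]\times N\big)\cup\big(D^k\times D^m\big),$$
where the $k$-handle is attached along $\{1\}\times S^{k-1}\times D^m$. Then $C$ is a connected cobordism of dimension $2n-2\geq 6$, with $\partial_-C=N$ and $\partial_+C\neq\emptyset$.

Attaching $[0,1]\times N\times D^2$ along $\varphi$ only thickens the collar $[-1,0]\times Y$. Hence attaching $C\times D^2$ amounts to attaching a $k$-handle along $S^{k-1}\times (D^m\times D^2)$. The disc $D^m\times D^2\subset D^{m+2}$ is isotopic to a concentric one, so this is the original handle. By Lemma \ref{lem:divisor}, we can replace $\varphi$ by an isocontact embedding $\psi$ for an overtwisted contact form $\alpha_N$. Thus, relative to $\partial_-W$,
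$$W=\big([-1,0]\times Y\big)\cup_\psi\big(C\times D^2_\delta\big).$$
We choose $\alpha$ as in Lemma \ref{lem:attach}.

\smallskip
\noindent\emph{Step 2: splitting the almost symplectic form.}
Since $\eta$ is adapted to $\xi$, we may assume after a homotopy that $\eta=d(e^s\alpha)$ on $[-1,0]\times Y$. Along $C=C\times\{0\}$, the form $\eta$ is a non-degenerate two-form on $TC\oplus\R^2$. Over $N$ it is the direct sum of $d(e^s\alpha_N)$ and $dx\wedge dy$.

The pair $(C,N)$ has a single relative cell, of dimension $k$. So the obstruction to deforming $\eta|_C$, relative to $N$, to a direct sum $\eta_C\oplus dx\wedge dy$ lies in
$$\pi_k\big(SO(2n)/U(n),\,SO(2n-2)/U(n-1)\big).$$
The map $J\mapsto J\partial_x$ is a fibration of $SO(2n)/U(n)$ over $S^{2n-2}$ with fibre $SO(2n-2)/U(n-1)$. Hence this group is $\pi_k(S^{2n-2})$, which vanishes because $k\leq 2n-3$. We obtain an almost symplectic form $\eta_C$ on $C$ that is adapted to $\ker\alpha_N$.

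\smallskip
\noindent\emph{Step 3: the Liouville form.}
By Theorem \ref{thm:BEM}, after a homotopy near $\partial_+C$ the form $\eta_C$ is adapted to some contact structure there as well. Theorem \ref{thm:EM} now gives a Liouville form $\lambda_C$ such that $d\lambda_C$ is homotopic to $\eta_C$ through adapted forms. By Section \ref{ss:cob}, we may assume that $\lambda_C=e^s\alpha_N$ near $N$ and that the homotopy is fixed along $N$.

Let $\lambda$ be the Liouville form on $W$ given by Lemma \ref{lem:attach}. The forms $d\lambda$ and $\eta$ agree on $[-1,0]\times Y$. Along $C$ we have $d\lambda=d\lambda_C\oplus dx\wedge dy$, which is homotopic to $\eta|_C$ relative to $N$. Since $W$ deformation retracts onto $([-1,0]\times Y)\cup C$, the forms $d\lambda$ and $\eta$ are homotopic on $W$ relative to $\partial_-W$.
\end{proof}

For a compact manifold $W$, the pair $(W,\partial W)$ is $2$-connected when the inclusion of the boundary is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$.

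\begin{corollary}\label{cor:domain}
Let $W$ be a compact manifold of dimension $2n\geq 6$ such that $(W,\partial W)$ is $2$-connected. Every almost symplectic form on $W$ is homotopic to $d\lambda$, where $(W,\lambda)$ is a Liouville domain.
\end{corollary}

\begin{proof}
Since $2\leq \dim W-4$, Wall's theorem \cite[Theorem 3]{Wa} shows that $W$ is built on $\partial W$ from handles of index at least three. The dual handles have index at most $2n-3$, so Theorem \ref{thm:liouville} applies.
\end{proof}

\begin{example}
Let $X$ be a closed stably almost complex manifold of odd dimension at least three. Then $TX\oplus\R^3$ admits a complex structure, so $X\times D^3$ is a Liouville domain. If $\dim X\geq5$, it has homology above the middle dimension and carries no Weinstein structure.
\end{example}

\section{Convex hypersurfaces with prescribed dividing set}\label{sec:convex}

In this section, $Z$ is a closed oriented manifold of dimension $2n$, with a separating hypersurface $\Gamma$, and $E=\R\nu\oplus TZ$. We fix a collar $[0,\pi]\times\Gamma\subset Z$ whose coordinate $\theta$ increases from $Z_+$ to $Z_-$, with $\Gamma=\{\theta=\pi/2\}$. Let $W_\pm\cong Z_\pm$ be the closure of the complement of the collar in $Z_\pm$. We give $W_+$ the orientation of $Z$ and $W_-$ the opposite one. They then induce the same boundary orientation on $\Gamma$.

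\subsection{The homological obstruction}

Define a unit section of $E$ by
$$\rho_\Gamma=\pm\nu\ \text{ on }W_\pm,\qquad \rho_\Gamma=\cos\theta\,\nu+\sin\theta\,\partial_\theta\ \text{ on the collar}.$$
Over $W_\pm$, the oriented bundle $\rho_\Gamma^\perp$ is $TW_\pm$. Over the collar it is $\R v_\theta\oplus T\Gamma$, where $v_\theta=\cos\theta\,\partial_\theta-\sin\theta\,\nu$. Note that $v_0$ and $v_\pi$ are the outward normals of $W_+$ and $W_-$. A positive non-degenerate two-form on $\rho_\Gamma^\perp$ is therefore equivalent to the following data.

\begin{definition}
A \emph{formal splitting along $\Gamma$} is a triple $(\eta_+,\zeta,\eta_-)$. Here $\eta_\pm$ are positive almost symplectic forms on $W_\pm$, and $\zeta$ is a path of almost contact structures on $\Gamma$ from the one induced by $\eta_+$ to the one induced by $\eta_-$. We denote by $\sigma(\eta_+,\zeta,\eta_-)$ the corresponding almost contact structure on $E$.
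\end{definition}

\begin{lemma}\label{lem:euler}
An almost contact structure $\xi$ on $E$ is homotopic to $\sigma(\eta_+,\zeta,\eta_-)$ for some formal splitting along $\Gamma$ if and only if \eqref{eq:euler} holds for every component of $Z$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is connected. Let $\rho$ be the unit section of $E$ determined by $\xi$. Since homotopies of $\rho$ lift, the first condition says that $\rho$ is homotopic to $\rho_\Gamma$.

Extend $v_\theta$ to a generic section of $\rho_\Gamma^\perp$. On $W_\pm$ this is a vector field that points outwards. The Poincar\'e--Hopf theorem and our choice of orientations give
$$\langle e(\rho_\Gamma^\perp),[Z]\rangle=\chi(Z_+)-\chi(Z_-).$$
The sphere bundle of $E$ has fibre $S^{2n}$. The only obstruction to a homotopy from $\rho$ to $\rho_\Gamma$ is thus their difference class $d\in H^{2n}(Z;\ZZ)=\ZZ$, and the homology classes of the two sections differ by $d$ times the fibre. The Euler class of the vertical tangent bundle takes the value $2$ on the fibre, and it pulls back to $e(\rho^\perp)$ under any section $\rho$. Hence the Euler numbers of $\rho^\perp$ and $\rho_\Gamma^\perp$ differ by $2d$. So $d=0$ if and only if \eqref{eq:euler} holds.
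\end{proof}

\subsection{Invariant contact forms and Liouville domains}

The correspondence in the next lemma goes back to Giroux \cite{Gi}. We need to identify the homotopy classes involved.

\begin{lemma}\label{lem:glue}
\begin{enumerate}
\item The almost contact structure of a positive $\R$-invariant contact form with dividing set $\Gamma$ is homotopic to $\sigma(d\lambda_+,\zeta,d\lambda_-)$, for some Liouville domains $(W_\pm,\lambda_\pm)$ and some path $\zeta$.
\item Let $(W_\pm,\lambda_\pm)$ be positively oriented Liouville domains that induce the same contact structure on $\Gamma$. Then there is a positive $\R$-invariant contact form with dividing set $\Gamma$ whose almost contact structure is homotopic to $\sigma(d\lambda_+,\mathrm{const},d\lambda_-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\alpha=u\,dt+\beta$. On the interior of $Z_\pm$, the form $\lambda_\pm=\beta/|u|$ satisfies
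$$(d\lambda_\pm)^n=\pm|u|^{-n-1}\big(u\,(d\beta)^n+n\,\beta\wedge du\wedge(d\beta)^{n-1}\big),$$
so it is symplectic by \eqref{eq:contact}. Also by \eqref{eq:contact}, we have $-du\wedge\beta\wedge(d\beta)^{n-1}>0$ on $\{|u|\leq c\}$ for a small $c>0$. We take this set as the collar, with $\theta$ a function of $u$. Then $\beta$ is a positive contact form on each level of $\theta$, and $(W_\pm,\lambda_\pm)$ are Liouville domains.

Let $R_\theta$ be the Reeb field of $\beta$ on the level $\theta$. Consider the section $\rho$ of $E$ that equals $\pm\nu$ on $W_\pm$ and $\cos\theta\,\nu+\sin\theta\,R_\theta$ on the collar. It satisfies $\alpha(\rho)>0$. Over $W_\pm$, the projection along $\rho$ identifies $d\alpha|_{\ker\alpha}$ with $|u|\,d\lambda_\pm$. Rotating $R_\theta$ to $\partial_\theta$ gives a homotopy from $\rho$ to $\rho_\Gamma$ that is fixed over $W_\pm$. We lift it to a homotopy of almost contact structures that is fixed over $W_\pm$.

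(2) We may assume that $\lambda_+=e^\theta\alpha_\Gamma$ near $\partial W_+$ and $\lambda_-=e^{\pi-\theta}\alpha_\Gamma$ near $\partial W_-$, for one contact form $\alpha_\Gamma$. Define
$$\alpha=\pm dt+\lambda_\pm\ \text{ on }W_\pm,\qquad \alpha=u(\theta)\,dt+g(\theta)\,\alpha_\Gamma\ \text{ on the collar}.$$
Here $(u,g)$ is a curve in the half-plane $g>0$ that equals $(1,e^\theta)$ near $0$ and $(-1,e^{\pi-\theta})$ near $\pi$. We choose it with $u(\pi/2)=0$ and turning counterclockwise around the origin, so that $ug'-gu'>0$. On the collar,
$$\alpha\wedge(d\alpha)^n=n\,g^{n-1}(ug'-gu')\,dt\wedge d\theta\wedge\alpha_\Gamma\wedge(d\alpha_\Gamma)^{n-1}>0 .$$
So $\alpha$ is a positive contact form with dividing set $\Gamma$.

Over $W_\pm$, the family $(\pm dt+\tau\lambda_\pm,d\lambda_\pm)$, $\tau\in[0,1]$, joins $\sigma(d\lambda_+,\mathrm{const},d\lambda_-)$ to $(\alpha,d\alpha)$. It remains to extend this homotopy over the collar, where it is prescribed for $(\theta,\tau)$ in the boundary of $[0,\pi]\times[0,1]$. Write $E=\ker\alpha_\Gamma\oplus\langle\nu,\partial_\theta,R\rangle$, with $R$ the Reeb field of $\alpha_\Gamma$. Each prescribed structure is the sum of a positive multiple of $d\alpha_\Gamma$ and an almost contact structure on $\R^3=\langle\nu,\partial_\theta,R\rangle$ that depends only on $(\theta,\tau)$. The space of almost contact structures on the vector space $\R^3$ is homotopy equivalent to $S^2$. It is simply connected, so the homotopy extends.
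\end{proof}

\subsection{Matching the contact boundaries}

Lazarev proved that almost contactomorphic manifolds admit smoothly trivial Weinstein cobordisms with contactomorphic convex ends \cite{La}. We need the convex ends to be equal, and we need to realize a given path of almost contact structures. The construction in Step 2 below is his.

\begin{proposition}\label{prop:match}
Let $\xi_0,\xi_1$ be contact structures on a closed manifold $\Gamma$ of dimension $2n-1\geq5$, and let $\zeta$ be a path of almost contact structures from $\xi_0$ to $\xi_1$. There are Liouville forms $\lambda_0,\lambda_1$ on $[0,1]\times\Gamma$ such that
\begin{itemize}
\item $\lambda_i$ induces $\xi_i$ on $\{0\}\times\Gamma$,
\item $\lambda_0$ and $\lambda_1$ induce the same contact structure on $\{1\}\times\Gamma$,
\item the path $p(\lambda_0)\cdot p(\lambda_1)^{-1}$ is homotopic to $\zeta$ with fixed ends.
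\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is connected. We write $\simeq$ for homotopy with fixed ends.

\smallskip
\noindent\emph{Step 1: a common concave end.}
Theorem \ref{thm:CMP} gives Weinstein cobordisms $A_i=([0,1]\times\Gamma,\kappa_i)$ from overtwisted structures $\xi_i^{ot}$ to $\xi_i$. By Theorem \ref{thm:BEM}, the path $p(\kappa_0)\cdot\zeta\cdot p(\kappa_1)^{-1}$ is homotopic to a path of contact structures $\ker\alpha_s$. For $L$ large, $e^{Ls}\alpha_s$ is a Liouville form on $[0,1]\times\Gamma$ that represents this path, and its Liouville field is transverse to all levels. We insert this cobordism below $A_1$. Now $A_0$ and $A_1$ have the same concave end $(\Gamma,\xi_0^{ot})$, and
\begin{equation}\label{eq:paths}
p(\kappa_0)^{-1}\cdot p(\kappa_1)\simeq\zeta .
\end{equation}

\smallskip
\noindent\emph{Step 2: stacking.}
Let $K_i\subset\Gamma=\partial_-A_i$ be the set of points whose Liouville trajectory never reaches $\partial_+A_i$. It is compact, and it is a finite union of submanifolds of dimension at most $n-1$. Contact vector fields span $T\Gamma$, and $2(n-1)<\dim\Gamma$. By parametric transversality, a small contact isotopy therefore moves $K_1$ off $K_0$. We use it to change the parametrization of $A_1$ near $\partial_-A_1$, which does not affect \eqref{eq:paths}. We also arrange that $\kappa_0$ and $\kappa_1$ induce the same contact form $\alpha$ on the concave end.

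Choose neighborhoods $U_i$ of $K_i$ with disjoint closures, and functions $h_i\colon\Gamma\to[0,1]$ supported in $U_i$ and equal to $1$ near $K_i$. For $q\notin K_i$, let $T_i(q)$ be the time at which the trajectory of $q$ reaches $\partial_+A_i$. Fix $c>0$ smaller than all these times. Slide $\partial_+A_i$ down along the flow, so that the trajectory of $q$ ends at time $c+h_i(q)(T_i(q)-c)$. This changes neither the contact boundary nor the homotopy class of $p(\kappa_i)$.

Now $A_i$ is the union of $([0,c]\times\Gamma,e^s\alpha)$ and a piece $H_i$, which contains all the handles and is attached inside $\{c\}\times U_i$. Attach both $H_0$ and $H_1$ to $[0,c]\times\Gamma$, and add a piece of symplectization on top. The result is a Liouville cobordism $(B,\lambda_B)$ with $\partial_-B=\Gamma$. It contains both $A_0$ and $A_1$, as collars of $\partial_-B$ disjoint from $\partial_+B$.

\smallskip
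\noindent\emph{Step 3: $B$ is a product.}
The cobordism $B$ is built on $\Gamma$ from the handles of $A_0$, attached over $U_0$, and those of $A_1$, attached over $U_1$. By van Kampen's theorem, $\pi_1(\Gamma)\to\pi_1(B)$ is an isomorphism. The handle chain complex of $(B,\Gamma)$ over $\ZZ[\pi_1(\Gamma)]$ is the direct sum of those of the pairs $(A_i,\Gamma)$. As each $A_i$ is a product, this complex is acyclic and has trivial Whitehead torsion. The dual handles have index at least $n\geq3$, so $\pi_1(\partial_+B)\to\pi_1(B)$ is an isomorphism too. Thus $B$ is an $s$-cobordism of dimension at least six, and hence a product \cite{Ke}.

\smallskip
\noindent\emph{Step 4: the homotopy class.}
By uniqueness of collars, there is a diffeomorphism $P_0\colon[-1,1]\times\Gamma\to B$ whose restriction to $[-1,0]\times\Gamma$ is, up to translation, the given parametrization of $A_0$. For the same reason, there is an isotopy $P_\tau$ of diffeomorphisms, constant on $\{\pm1\}\times\Gamma$, such that $P_1$ restricts to the parametrization of $A_1$. Let $\lambda_i$ be the restriction of $P_i^*\lambda_B$ to $[0,1]\times\Gamma$, for $i=0,1$. The first two properties hold by construction. The family $P_\tau^*\lambda_B$ shows that
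$$p(\kappa_0)\cdot p(\lambda_0)\simeq p(\kappa_1)\cdot p(\lambda_1).$$
Together with \eqref{eq:paths}, this gives $p(\lambda_0)\cdot p(\lambda_1)^{-1}\simeq\zeta$.
\end{proof}

\section{Fully overtwisted $b$-contact structures}\label{sec:fot}

Let $(M,Z)$ be a closed oriented $b$-manifold of dimension $2n+1$, let $\xi$ be a formal $b$-contact structure, and let $\Gamma\subset Z$ be a separating hypersurface. The restriction $\xi|_Z$ is an almost contact structure on $E$. We pass from $Z$ to $M$ by the argument of \cite{CO}.

\begin{lemma}\label{lem:extend}
If $\xi|_Z$ is homotopic to the almost contact structure of an $\R$-invariant contact form with dividing set $\Gamma$, then $\xi$ is homotopic to a fully overtwisted $b$-contact structure with dividing set $\Gamma$.
\end{lemma}

\begin{proof}
Let $u\,dt+\beta$ be the contact form. Then $\alpha=u\frac{dz}{z}+\beta$ is a $b$-contact form on a collar of $Z$. The collar deformation retracts onto $Z$, so $\xi$ is homotopic to a formal $b$-contact structure that equals $(\alpha,d\alpha)$ near $\{|z|\leq\varepsilon\}$, for some $\varepsilon>0$. On each component of $M\setminus Z$ this is an ordinary almost contact structure. We apply Theorem \ref{thm:BEM} to each component, relative to its intersection with $\{|z|\leq\varepsilon\}$.
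\end{proof}

The next theorem holds for an arbitrary $\Gamma$. Its second condition requires no relation between the contact structures that $\lambda_+$ and $\lambda_-$ induce on $\Gamma$, other than the formal one given by $\zeta$.

\begin{theorem}\label{thm:criterion}
If $n\geq3$, the following are equivalent.
\begin{enumerate}
\item $\xi$ is homotopic to a $b$-contact structure with dividing set $\Gamma$.
\item $\xi|_Z$ is homotopic to $\sigma(\eta_+,\zeta,\eta_-)$ for a formal splitting along $\Gamma$ in which each $\eta_\pm$ is homotopic to $d\lambda_\pm$, with $(W_\pm,\lambda_\pm)$ a Liouville domain.
\item $\xi$ is homotopic to a fully overtwisted $b$-contact structure with dividing set $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (1). By Section \ref{ss:b} and Lemma \ref{lem:glue}(1), condition (1) implies (2).

Assume (2). Absorbing the boundary values of the homotopies into $\zeta$, we may suppose that $\eta_\pm=d\lambda_\pm$. Then $\zeta$ joins two contact structures on $\Gamma$. Let $\lambda_0,\lambda_1$ be given by Proposition \ref{prop:match}. Concatenate $\lambda_+$ with $\lambda_0$, and $\lambda_-$ with $\lambda_1$. After absorbing the added collars, we obtain Liouville domains $(W_\pm,\lambda'_\pm)$ that induce the same contact structure on $\Gamma$. Shifting the paths $p(\lambda_i)$ from these collars into the middle entry of the formal splitting gives homotopies
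$$\sigma(d\lambda'_+,\mathrm{const},d\lambda'_-)\simeq\sigma\big(d\lambda_+,\,p(\lambda_0)\cdot p(\lambda_1)^{-1},\,d\lambda_-\big)\simeq\sigma(d\lambda_+,\zeta,d\lambda_-).$$
Now (3) follows from Lemma \ref{lem:glue}(2) and Lemma \ref{lem:extend}.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $n\geq3$ and that the pairs $(Z_\pm,\Gamma)$ are $2$-connected. Then $\xi$ is homotopic to a fully overtwisted $b$-contact structure with dividing set $\Gamma$ if and only if \eqref{eq:euler} holds for every component of $Z$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:domain}, every almost symplectic form on $W_\pm$ is homotopic to the differential of a Liouville form. So condition (2) of Theorem \ref{thm:criterion} only asks that $\xi|_Z$ come from some formal splitting along $\Gamma$. By Lemma \ref{lem:euler}, this is equivalent to \eqref{eq:euler}.
\end{proof}

If $Z$ is connected, it bounds in $M$, and so $\langle e(\xi),[Z]\rangle=0$. Condition \eqref{eq:euler} then reads $\chi(Z_+)=\chi(Z_-)$, whatever $\xi$ is.

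\begin{corollary}\label{cor:sphere}
Suppose that $n\geq 3$, that $M$ is stably almost complex and that $Z$ is $2$-connected, as is the case for $(S^{2n+1},S^{2n})$. A connected and simply connected separating hypersurface $\Gamma\subset Z$ is the dividing set of a $b$-contact structure if and only if $\chi(Z_+)=\chi(Z_-)$. It then occurs in every homotopy class of formal $b$-contact structures.
\end{corollary}

\begin{proof}
The halves $Z_\pm$ are connected, and they are simply connected because $\pi_1(Z)=\pi_1(Z_+)*\pi_1(Z_-)$. By excision, $H_2(Z_\pm,\Gamma)\cong H_2(Z,Z_\mp)$. This group vanishes, since $H_2(Z)=0$ and $H_1(Z_\mp)=0$. By the relative Hurewicz theorem the pairs $(Z_\pm,\Gamma)$ are $2$-connected. The claim follows from Theorems \ref{thm:criterion} and \ref{thm:main}.
\end{proof}

\begin{example}
Let $Z_+\subset S^{2n}$ be a regular neighborhood of a standard $S^2\vee S^3$. Its boundary is simply connected and $\chi(Z_\pm)=1$, so it is a dividing set on $(S^{2n+1},S^{2n})$ for every $n\geq 3$. By Alexander duality, $H_{2n-3}(Z_-)\neq0$. For $n\geq4$, the half $Z_-$ therefore admits no Weinstein structure.
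\end{example}

\begin{remark}
In dimension three the dividing set also determines the structure near $Z$, which leads to the uniqueness part of \cite[Theorem 1]{CO}. This fails for $n\geq3$. There are Liouville forms $\lambda$ on $D^{2n}$ whose boundary is not the standard contact sphere; see for instance \cite{La}. Lemma \ref{lem:glue}(2) with $\lambda_+=\lambda_-=\lambda$ then gives a germ along $S^{2n}$ with the same dividing set and formal class as the standard one, but with a different contact structure on the leaf $\Gamma$.
\end{remark}

\section{Towards arbitrary dividing sets}\label{sec:towards}

By Lemmas \ref{lem:euler} and \ref{lem:glue}, every dividing set satisfies \eqref{eq:euler}. It also meets every component of $Z$, since a closed manifold has no exact symplectic form. We now discuss whether these two conditions suffice.

\subsection{Dimension five}

For $n=2$, the bound $2n-3$ allows handles of index zero and one. The conclusion of Theorem \ref{thm:main} holds in this range, and it fails at the next index.

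\begin{theorem}\label{thm:five}
\begin{enumerate}
\item Let $(M,Z)$ be a closed oriented $b$-manifold of dimension five. If $Z_+$ and $Z_-$ are built from handles of index at most one, then every formal $b$-contact structure is homotopic to a fully overtwisted $b$-contact structure with dividing set $\Gamma$.
\item There are a connected hypersurface $Z\subset S^5$ and a separating three-sphere $\Gamma\subset Z$ such that $Z_\pm$ are built from handles of index at most two and $\chi(Z_+)=\chi(Z_-)$, but $\Gamma$ is not the dividing set of any $b$-contact structure on $(S^5,Z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We work on one component of $Z$ at a time, so assume that $Z$ is connected. A four-dimensional connected one-handlebody has connected boundary. Hence $Z_+$ and $Z_-$ are connected, and $\Gamma\cong\#^g(S^1\times S^2)$. Both $W_+$ and $W_-$ carry positively oriented Weinstein structures. The induced contact structures on $\Gamma$ are tight, hence isotopic \cite{El92,Col}. Their coorientations can be matched by changing the sign of one Liouville form, which preserves the orientation in dimension four. Lemma \ref{lem:glue}(2) now gives an $\R$-invariant contact form with dividing set $\Gamma$.

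The maps $H_1(\Gamma)\to H_1(Z_\pm)$ are isomorphisms, so $H_1(Z)=\ZZ^g$. As $\chi(Z)=2-2g$, we get $H^2(Z;\ZZ)=0$. Almost contact structures on $E$ are sections of a bundle with fibre $SO(5)/U(2)=\mathbb{CP}^3$, whose only non-trivial homotopy group in degrees up to four is $\pi_2=\ZZ$. They are therefore all homotopic, and Lemma \ref{lem:extend} applies.

(2) Let $P$ be the complement of an open ball in $S^2\times S^2$. Since $S^2\times S^2$ embeds in $S^5$, so does $P\times[-1,1]$. Let $Z$ be its boundary with the corners rounded, and let $\Gamma=\partial P\times\{0\}$. Both halves are diffeomorphic to $P$, which has one handle of index zero and two of index two.

If $\Gamma$ were a dividing set, then $P$ would be a Liouville domain by Lemma \ref{lem:glue}(1). Its boundary would be a tight three-sphere, hence the standard one \cite{El92}. But every exact symplectic filling of the standard three-sphere is diffeomorphic to a ball \cite{Gr,McD90}, whereas $H_2(P)\neq0$.
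\end{proof}

\subsection{The top two indices}

In higher dimensions, a counterexample of this kind would require an almost symplectic manifold with boundary whose homotopy class contains no Liouville form.

\begin{corollary}
Fix $n\geq3$. Each of the following statements implies the next.
\begin{enumerate}
\item On every compact connected $2n$-manifold with non-empty boundary, every almost symplectic form is homotopic to the symplectic form of a Liouville domain.
\item On every closed oriented $b$-manifold of dimension $2n+1$, the conclusion of Theorem \ref{thm:main} holds for every $\Gamma$ that meets each component of $Z$.
\item Every compact connected almost symplectic $2n$-manifold with non-empty boundary is diffeomorphic to a Liouville domain.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\Gamma$ meets each component of $Z$, then each component of $W_\pm$ has non-empty boundary. So (1) implies (2) by Lemma \ref{lem:euler} and Theorem \ref{thm:criterion}.

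Let $W$ be as in (3). Put $M=\partial(W\times[-1,1]^2)$ and $Z=\partial(W\times[-1,1]\times\{0\})$, with the corners rounded. Then $M$ is stably almost complex, so $(M,Z)$ has a formal $b$-contact structure. The hypersurface $Z$ is the double of $W$ along $\Gamma=\partial W$. It is connected and its halves are diffeomorphic, so \eqref{eq:euler} holds. By (2) and Lemma \ref{lem:glue}(1), the manifold $W$ is a Liouville domain.
\end{proof}

The manifolds in (1) are built from handles of index at most $2n-1$, and Theorem \ref{thm:liouville} handles all indices up to $2n-3$. Our method stops there. The cobordism $C$ in its proof is exact, so by Stokes' theorem it must have a convex end, and it cannot contain an essential handle of index $2n-2$. We do not know whether (1) holds.

\begin{thebibliography}{99}

\bibitem{Av} R. Avdek. \emph{Liouville hypersurfaces and connect sum cobordisms}. J. Symplectic Geom. 19 (2021). arXiv:1204.3145.

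\bibitem{BEM} M. S. Borman, Y. Eliashberg, E. Murphy. \emph{Existence and classification of overtwisted contact structures in all dimensions}. Acta Math. 215 (2015), 281--361.

\bibitem{Br} J. Breen. \emph{Folded symplectic forms in contact topology}. arXiv:2311.16058.

\bibitem{HH} J. Breen, A. Christian, K. Honda, Y. Huang. \emph{Convex hypersurface theory in contact topology}. arXiv:1907.06025.

\bibitem{CO} R. Cardona, C. Oms. \emph{Existence and classification of $b$-contact structures}. arXiv:2207.12055.

\bibitem{CMP} R. Casals, E. Murphy, F. Presas. \emph{Geometric criteria for overtwistedness}. J. Amer. Math. Soc. 32 (2019), 563--604. Numbering as in arXiv:1503.06221.

\bibitem{CPP} R. Casals, D. M. Pancholi, F. Presas. \emph{The Legendrian Whitney trick}. Geom. Topol. 25 (2021). Numbering as in arXiv:1908.04828.

\bibitem{CE} K. Cieliebak, Y. Eliashberg. \emph{From Stein to Weinstein and Back}. AMS Colloquium Publications 59, Providence, RI, 2012.

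\bibitem{Col} V. Colin. \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}. C. R. Acad. Sci. Paris S\'er. I Math. 324 (1997), 659--663.

\bibitem{El90} Y. Eliashberg. \emph{Topological characterization of Stein manifolds of dimension $>2$}. Internat. J. Math. 1 (1990), 29--46.

\bibitem{El92} Y. Eliashberg. \emph{Contact 3-manifolds twenty years since J. Martinet's work}. Ann. Inst. Fourier 42 (1992), 165--192.

\bibitem{EM} Y. Eliashberg, E. Murphy. \emph{Making cobordisms symplectic}. J. Amer. Math. Soc. 36 (2023), 1--29. Numbering as in arXiv:1504.06312.

\bibitem{EP} Y. Eliashberg, D. Pancholi. \emph{Honda--Huang's work on contact convexity revisited}. arXiv:2207.07185.

\bibitem{Ge94} H. Geiges. \emph{Symplectic manifolds with disconnected boundary of contact type}. Internat. Math. Res. Notices (1994), no. 1, 23--30.

\bibitem{Ge} H. Geiges. \emph{An Introduction to Contact Topology}. Cambridge Univ. Press, Cambridge, 2008.

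\bibitem{Gi} E. Giroux. \emph{Convexit\'e en topologie de contact}. Comment. Math. Helv. 66 (1991), 637--677.

\bibitem{Gr} M. Gromov. \emph{Pseudo holomorphic curves in symplectic manifolds}. Invent. Math. 82 (1985), 307--347.

\bibitem{Hu} Y. Huang. \emph{A dynamical construction of Liouville domains}. arXiv:1910.14132.

\bibitem{Ke} M. Kervaire. \emph{Le th\'eor\`eme de Barden--Mazur--Stallings}. Comment. Math. Helv. 40 (1965), 31--42.

\bibitem{La} O. Lazarev. \emph{Maximal contact and symplectic structures}. J. Topol. 13 (2020). arXiv:1810.11728.

\bibitem{MNW} P. Massot, K. Niederkr\"uger, C. Wendl. \emph{Weak and strong fillability of higher dimensional contact manifolds}. Invent. Math. 192 (2013), 287--373.

\bibitem{McD90} D. McDuff. \emph{The structure of rational and ruled symplectic 4-manifolds}. J. Amer. Math. Soc. 3 (1990), 679--712.

\bibitem{McD91} D. McDuff. \emph{Symplectic manifolds with contact type boundaries}. Invent. Math. 103 (1991), 651--671.

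\bibitem{MO} E. Miranda, C. Oms. \emph{Contact structures with singularities: from local to global}. J. Geom. Phys. 192 (2023), 104957.

\bibitem{Mi} Y. Mitsumatsu. \emph{Anosov flows and non-Stein symplectic manifolds}. Ann. Inst. Fourier 45 (1995), 1407--1421.

\bibitem{Wa} C. T. C. Wall. \emph{Geometrical connectivity I}. J. London Math. Soc. (2) 3 (1971), 597--604.

\end{thebibliography}

\end{document}
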